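\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\title[Projective Lagrangians]{Projective Lagrangians and Logarithmic
  Crofton Formulas. Hilbert's Fourth Problem for Non-symmetric Metrics
  and for Areas.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\N}{\mathcal N}
\newcommand{\dv}{\bar d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pv}{p.v.}

\begin{document}
\maketitle

{\bf 1. The main construction.}
Let $L(x,\dot x)$ be a smooth first order Lagrangian of $r$-dimensional
paths in an open subset of $\RP^n$, $n\ge2$, whose action is invariant
under orientation preserving changes of parameters. We call $L$
\emph{projective} if all $r$-planes are extremals. The smooth form of
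Hilbert's fourth problem is to find all projective Finsler metrics
($r=1$). We solve it, and its continuous form, without the usual
assumption that length is independent of direction
(Theorems~\ref{main}--\ref{plane}). We also find all smooth projective
$r$-dimensional areas on $\RP^n$ (Theorems~\ref{area} and~\ref{crofton}).

The starting point is an idea of Voronov~\cite{V}. A family $\Gamma_s$ of
$r$-paths is a single $(r+1)$-path, with $t^{r+1}=s$. It carries the
Lagrangian $\dv L=\dot x^A_{r+1}\,\delta L/\delta x^A$, which plays the
role of an exterior differential. As in~\cite{V}, we insert a compactly
supported weight $\chi(t^1,\dots,t^r)$ into the action. Integration by
parts gives the Stokes formula in the form
\begin{equation}\label{stokes}
 \frac{d}{ds}\int_{\Gamma_s}\chi L\,dt=\int\chi\,\dv L\,dt-
 \int\frac{\partial\chi}{\partial t^i}\,
 \frac{\partial L}{\partial\dot x^A_i}\,\dot x^A_{r+1}\,dt .
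\end{equation}
A Lagrangian is projective exactly when it is closed, $\dv L=0$, on all
families of flat paths.

Take $r=1$ and an open convex set $\Omega\subset\R^n$. The Lagrangian is
then a function $F(x,v)$, smooth for $v\ne0$ and positively homogeneous of
degree one in $v$. On a family of segments,
$\dv F=\dot x_2^i(F_{x^i}-v^jF_{x^jv^i})$. If the bracket vanishes, then
differentiation in $v^k$ gives
$F_{x^iv^k}-F_{x^kv^i}=v^jF_{x^jv^iv^k}$. One side is skew in $i,k$ and the
other is symmetric, so both are zero. Hence the Hessian $F_{vv}(x+tv,v)$
does not depend on $t$, and
\begin{equation}\label{hamel}
 F_{x^iv^k}=F_{x^kv^i}.
\end{equation}
Conversely, \eqref{hamel} and Euler's identity imply that $F$ is
projective. These equations are due to Hamel~\cite{H}. They have the form
of John's system~\cite{J}, which also arises in Voronov's complex.

Let $\Omega^*$ be the set of $(\xi,p)\in S^{n-1}\times\R$ such that the
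hyperplane $\xi\cdot x=p$ meets $\Omega$. Parity on $\Omega^*$ refers to
the map $(\xi,p)\mapsto(-\xi,-p)$. Denote by $\N(\Omega)$ the closed linear
span in $C^\infty(\Omega^*)$ of the odd functions
\begin{equation}\label{gen}
 p^m\,Y(\xi),\qquad m\ge0,\quad \deg Y=m+3,\ m+5,\ \dots,
\end{equation}
where $Y$ is a spherical harmonic.

\begin{theorem}\label{main}
The projective Lagrangians of curves in $\Omega$ are exactly
\begin{multline}\label{formula}
 F(x,v)=\int_{S^{n-1}}|\xi\cdot v|\;g_+(\xi,\xi\cdot x)\,d\xi\\
 +\int_{S^{n-1}}(\xi\cdot v)\log|\xi\cdot v|\;g_-(\xi,\xi\cdot x)\,d\xi
 +df_x(v),
\end{multline}
where $g_+\in C^\infty(\Omega^*)$ is even, $g_-\in\N(\Omega)$ and
$f\in C^\infty(\Omega)$. The data $g_+,g_-,df$ are determined by $F$. For
$|v|=1$ the Hessian $F_{vv}$ is the following quadratic form in
$w\in v^\perp$:
\begin{equation}\label{hess}
 2\int_{\xi\perp v}(\xi\cdot w)^2g_+(\xi,\xi\cdot x)\,d\xi
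 +\pv\!\int_{S^{n-1}}\frac{(\xi\cdot w)^2}{\xi\cdot v}\,
 g_-(\xi,\xi\cdot x)\,d\xi .
\end{equation}
Thus $F$ is a Finsler metric if and only if \eqref{hess} is positive
definite and $F>0$. For $f=0$ the second condition follows from the first.
Every $g_-\in\N(\Omega)$ occurs in some Finsler metric on $\Omega$.
\end{theorem}

\begin{proof}
Put $\kappa(t)=|t|+t\log|t|$, and for $\gamma\in C^\infty(S^{n-1})$ put
$$
 T\gamma(v)=\int_{S^{n-1}}\kappa(\xi\cdot v)\gamma(\xi)\,d\xi .
$$
Since $T$ commutes with rotations, it acts continuously on
$C^\infty(S^{n-1})$. For $\lambda>0$,
\begin{equation}\label{scale}
 T\gamma(\lambda v)=\lambda\,T\gamma(v)
 +\lambda\log\lambda\;v\cdot\!\int\xi\,\gamma(\xi)\,d\xi .
\end{equation}
We extend $\gamma$ to $\R^n\setminus0$ as a homogeneous function of degree
$-n-1$, and write $\gamma_\pm$ for its even and odd parts.

\begin{lemma}\label{fibre}
Let $h$ be real, smooth on $\R^n\setminus0$ and positively homogeneous of
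degree one. There is a unique $\gamma$ such that $h-T\gamma$ is linear. It
depends continuously on $h$, satisfies $\int\xi\,\gamma\,d\xi=0$, and is
found from the Fourier transform of $h$:
\begin{equation}\label{fourier}
 \widehat h=-2(2\pi)^{n-1}(2\gamma_+-i\pi\gamma_-)
 \quad\text{on }\R^n\setminus0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\kappa''=2\delta+\pv\,(1/t)$, so
$\widehat\kappa(\tau)=-(2-i\pi\sgn\tau)/\tau^2$ for $\tau\ne0$. On a test
function $\varphi$ supported away from $0$, the Fourier transform of
$\kappa(\xi\cdot v)$ takes the value
$(2\pi)^{n-1}\int\widehat\kappa(\tau)\varphi(\tau\xi)\,d\tau$. Integrating
against $\gamma$, we see that $\widehat{T\gamma}$ equals the right side
of~\eqref{fourier} away from $0$. This proves uniqueness.

Away from $0$, the distribution $\widehat h$ is smooth and homogeneous of
degree $-n-1$ \cite[\S7.1]{Ho}. Its even part is real and its odd part is
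imaginary. So \eqref{fourier} defines a real $\gamma$, and $h-T\gamma$ is a
polynomial. This polynomial vanishes at $0$ and is $O(|v|\log|v|)$ at
infinity, so it is linear. Now \eqref{scale} gives
$\int\xi\,\gamma\,d\xi=0$. Continuity follows from the closed graph
theorem.
\end{proof}

By the Funk--Hecke theorem, $T$ multiplies the spherical harmonics of
degree $j$ by a number $\lambda_j$. The uniqueness in the lemma shows that
\begin{equation}\label{nonzero}
 \lambda_j\ne0\quad\text{for } j\ne1 .
\end{equation}

Let $F$ be projective. Applying Lemma~\ref{fibre} at each $x$, we obtain a
smooth function $\gamma(x,\xi)$. The Fourier transform of~\eqref{hamel} in
$v$ reads $\xi_k\gamma_{x^i}=\xi_i\gamma_{x^k}$. Hyperplane sections of
$\Omega$ are connected, so $\gamma(x,\xi)=g(\xi,\xi\cdot x)$ for $|\xi|=1$,
with $g=g_++g_-\in C^\infty(\Omega^*)$. Moreover,
\begin{equation}\label{balance}
 \int_{S^{n-1}}\xi\,g(\xi,\xi\cdot x)\,d\xi=0
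 \quad\text{for all }x\in\Omega .
\end{equation}

For any smooth $g$ satisfying \eqref{balance}, the function
$F_g=\int\kappa(\xi\cdot v)g(\xi,\xi\cdot x)\,d\xi$ is homogeneous,
by~\eqref{scale}. It is projective, because
$$
 (F_g)_{x^iv^k}=\int\xi_i\xi_k\,\kappa'(\xi\cdot v)\,
 \partial_pg(\xi,\xi\cdot x)\,d\xi
$$
is symmetric. By parity, $F_g$ is the sum of the two integrals
in~\eqref{formula}. If $g$ comes from $F$, then $F-F_g$ is a $1$-form
satisfying~\eqref{hamel}, hence is exact. Even functions satisfy
\eqref{balance} automatically. So the first two assertions of the theorem
reduce to the following lemma.

\begin{lemma}\label{null}
An odd function $g\in C^\infty(\Omega^*)$ satisfies \eqref{balance} if and
only if $g\in\N(\Omega)$.
\end{lemma}

\begin{proof}
The functions \eqref{gen} satisfy \eqref{balance}, since
$\xi\,(\xi\cdot x)^m$ has degree less than $\deg Y$. For the converse we
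use the Hahn--Banach theorem. Let $u$ be an odd distribution with compact
support in $\Omega^*$ that annihilates \eqref{gen}. We must show that it
annihilates every $g$ satisfying \eqref{balance}.

Euclidean motions act transitively on $S^{n-1}\times\R$, a translation
acting by $p\mapsto p+\xi\cdot a$. They preserve the span of \eqref{gen}.
Averaging $u$ over motions near the identity, we may therefore assume that
$u$ is smooth. The moment $\int u\,p^m\,dp$ has parity $(-1)^{m+1}$ and
contains no harmonics of degree above $m+1$. So it is the restriction of a
homogeneous polynomial of degree $m+1$. Hence $\partial_pu$ is even, and
for every $m$ its $m$-th moment is the restriction of a homogeneous
polynomial of degree $m$.

By the Helgason--Ludwig theorem \cite[Ch.~I, \S2]{He}, a smooth compactly
supported function with these two properties is the Radon transform
$\mathcal R\varphi$ of some $\varphi\in C_c^\infty(\R^n)$. Furthermore, if
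$\mathcal R\varphi$ vanishes on all hyperplanes missing a compact convex
set, then $\varphi$ is supported in that set. Thus
$\partial_pu=\mathcal R\varphi$ with $\varphi\in C_c^\infty(\Omega)$. The
zeroth moment gives $\int\varphi=0$, so $\varphi=\operatorname{div}X$ with
$X\in C_c^\infty(\Omega,\R^n)$. Then
$\mathcal R\varphi=\partial_p(\xi\cdot\mathcal RX)$, so
$u=\xi\cdot\mathcal RX$, and
$$
 \int u\,g\,d\xi\,dp=\int_\Omega X(x)\cdot
 \Big(\int\xi\,g(\xi,\xi\cdot x)\,d\xi\Big)dx=0 .
$$
This proves the lemma.
\end{proof}

Formula \eqref{hess} follows from the expression for $\kappa''$. Suppose it
is positive definite. Then $F_g(x,\cdot)$ is the support function of a
convex body with nonempty interior. It has no harmonic of degree one, so
the origin is the Steiner point of this body. The Steiner point is
interior, and hence $F_g>0$.

Finally, let $g_-\in\N(\Omega)$ be given. Exhaust $\Omega$ by compact
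convex sets $K_i\subset\operatorname{int}K_{i+1}$, with
$K_0=K_1=\varnothing$. For $i\ge1$ let $A_i$ be the compact set of oriented
lines that meet $K_{i+1}$ and miss $\operatorname{int}K_i$. Choose a smooth
even $\psi_i\ge0$ that is positive exactly on the hyperplanes missing
$K_{i-1}$. Among the hyperplanes containing a line of $A_i$, these form a
nonempty open set. So the contribution of $\psi_i$ to \eqref{hess} is
positive definite on $A_i$ and nonnegative everywhere. The sum
$g_+=\sum C_i\psi_i$ is locally finite on $\Omega^*$, and for large $C_i$
it makes \eqref{hess} positive definite.
\end{proof}

If $\Omega$ is $\R^n$ or a ball centered at $0$, the projections onto
spherical harmonics in $\xi$ are continuous on $C^\infty(\Omega^*)$. Then
$\N(\Omega)$ consists exactly of the smooth odd functions whose component
of degree $j$ is zero for $j<3$ and is a polynomial in $p$ of degree at
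most $j-3$ for $j\ge3$.

\medskip
{\bf 2. Application to Hilbert's fourth problem.}
By a \emph{projective distance} on $\Omega$ we mean a continuous function
$\rho:\Omega\times\Omega\to\R$ such that
$$
 \rho(a,c)\le\rho(a,b)+\rho(b,c),\quad
 \text{with equality for } b\in[a,c].
$$
The metrics of Hilbert's problem are the ones that are positive off the
diagonal. We do not impose this, so that $f(b)-f(a)$ may be added freely.

For symmetric metrics the problem was solved by Pogorelov~\cite{P},
Ambartzumian~\cite{Am}, Alexander~\cite{Al} and Szab\'o~\cite{Sz},
following Busemann's integral-geometric construction (see~\cite{B}). Smooth
solutions are given by the first integral in~\eqref{formula}, continuous
ones are their limits, and in the plane all solutions come from measures on
lines. The Fourier transform in $v$ was used in this setting by \'Alvarez
Paiva and Fernandes (see~\cite{AF}).

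Without symmetry, Hamel~\cite{H} studied smooth solutions in low
dimensions. In the plane he obtained an integral formula subject to a side
condition. \'Alvarez Paiva~\cite{A1} proved that on the whole of $\RP^n$ a
projective Finsler metric is a symmetric one plus an exact form; further
rigidity results are in~\cite{A2,AB}. Non-symmetric norms and Funk metrics
show that this fails on convex domains of $\R^n$. To my knowledge that case
has remained open (see \cite{B,Pa,A1}). Theorem~\ref{main} and the next two
theorems give the counterparts of all three parts of the symmetric
solution.

\begin{theorem}\label{limit}
The projective distances on $\Omega$ are exactly the locally uniform limits
of functions $\int_{[a,b]}F_i$ with the following properties. Each $F_i$ is
given by \eqref{formula} on a convex open set $\Omega_i$, these sets
exhaust $\Omega$, the form \eqref{hess} is positive definite, and $g_-$ is
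a finite combination of the functions \eqref{gen}.
\end{theorem}

\begin{proof}
Let $F$ be projective and convex in $v$, and let
$\rho(a,b)=\int_{[a,b]}F$. On a family of segments issuing from $a$, only
the boundary term of the Stokes formula survives. Indeed, with $F_v$
evaluated at $(a+t(x-a),x-a)$,
$$
 \partial_x\rho(a,x)=\int_0^1\frac{d}{dt}(tF_v)\,dt=F_v(x,x-a).
$$
By convexity, $F_v(x,x-a)\cdot w\le F(x,w)$. Integration along $[b,c]$
gives the triangle inequality when $a\notin[b,c]$, and continuity gives it
in general. So $\rho$ is a projective distance, and the same holds for
limits.

Conversely, let $\rho$ be a projective distance. We smooth it by averaging,
as in~\cite{P}. Take a ball in $\Omega$ with center $o$, and a unit vector
$v$. For $x$ in the ball, let $x'$ be its orthogonal projection to
$o+v^\perp$. Put $u_v(x)=\rho(x',x)$ if $(x-o)\cdot v\ge0$, and
$u_v(x)=-\rho(x,x')$ otherwise. This function is continuous in $(x,v)$, and
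$\rho(x,x+sv)=u_v(x+sv)-u_v(x)$ for $s\ge0$. Hence the \emph{Lagrangian}
\begin{equation}\label{weak}
 F(x,v)=\lim_{s\to0+}s^{-1}\rho(x,x+sv)=v\cdot\nabla u_v(x)
\end{equation}
exists as a distribution in $x$. It depends continuously on $v$ and on
$\rho$.

Average $\rho$ over small translations, with a smooth nonnegative weight.
On a slightly smaller domain we get a projective distance which,
by~\eqref{weak}, is the integral over segments of a continuous Lagrangian.
Average again, over motions near the identity. These act transitively on
unit tangent vectors, so the Lagrangian becomes smooth. The triangle
inequality for small triangles shows that it is convex in $v$. Segments
minimize the action among polygonal lines, hence among regular curves, so
the Lagrangian is projective.

Now add $\eps|v|$ to make the Hessian positive definite, and apply
Theorem~\ref{main}. Approximating $g_-$ by a finite combination
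of~\eqref{gen} preserves positive definiteness over any given compact set.
\end{proof}

Now let $n=2$. Consider a nonnegative Radon measure $\nu$ on the space of
oriented lines meeting $\Omega$. We call it \emph{balanced} if the lines
through any point of $\Omega$ form a null set, and every segment in
$\Omega$ is crossed by equal masses in the two directions. Let
$\angle(\ell,v)\in[0,\pi]$ be the angle between $v$ and the direction of
$\ell$, and put
\begin{equation}\label{angle}
 \rho_\nu(a,b)=\frac1{2\pi}\int_{\ell\cap[a,b]\ne\varnothing}
 \big(\pi-\angle(\ell,b-a)\big)\,d\nu(\ell),\qquad \rho_\nu(a,a)=0 .
\end{equation}

\begin{theorem}\label{plane}
The projective distances on a convex plane domain are exactly the functions
$\rho(a,b)=\rho_\nu(a,b)+f(b)-f(a)$, with $\nu$ balanced and $f$
continuous. The measure $\nu$ is unique. For a nondegenerate triangle,
$\rho(a,b)+\rho(b,c)-\rho(a,c)$ is the measure of the set of lines that
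enter it through $[a,b]$ and leave it through $[b,c]$.
\end{theorem}

\begin{proof}
Let $\nu$ be balanced. Since pencils are null sets, $\rho_\nu$ is additive
along lines, and it is continuous by dominated convergence.

Let $\phi$ be the direction angle of $\ell$, and $\theta$ that of an
oriented segment. Put $\epsilon(\ell)=\sgn\sin(\phi-\theta)$ if $\ell$
separates the ends of the segment, and $\epsilon(\ell)=0$ otherwise. Then
$\int\epsilon\,d\nu=0$. Let $\sigma$ be the $2\pi$-periodic function equal
to $\pi-\alpha$ for $0\le\alpha<2\pi$. Almost everywhere, the integrand
of~\eqref{angle} is $\epsilon(\ell)\sigma(\phi-\theta)$.

Give the indices $1,2,3$ to the sides $ab$, $bc$, $ac$. After a reflection
we may assume $\theta_1<\theta_3<\theta_2<\theta_1+\pi$. We have
$\epsilon_3=\epsilon_1+\epsilon_2$ almost everywhere, and
\begin{align*}
 \sigma(\phi-\theta_1)-\sigma(\phi-\theta_3)
  &=\theta_1-\theta_3+2\pi\,\mathbf 1_{[\theta_1,\theta_3)}(\phi),\\
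 \sigma(\phi-\theta_2)-\sigma(\phi-\theta_3)
  &=\theta_2-\theta_3-2\pi\,\mathbf 1_{[\theta_3,\theta_2)}(\phi).
\end{align*}
Multiply these by $\epsilon_1$ and $\epsilon_2$ respectively, add, and
integrate. The constants drop out because $\nu$ is balanced. So
$\rho_\nu(a,b)+\rho_\nu(b,c)-\rho_\nu(a,c)$ equals
$$
 \nu\{\ell\text{ meets }[a,b],\ \theta_1<\phi<\theta_3\}
 +\nu\{\ell\text{ meets }[b,c],\ \theta_3\le\phi<\theta_2\}.
$$
Up to pencils, these two sets partition the set in the statement. In
particular, $\rho_\nu$ is a projective distance.

For the converse, suppose first that $\rho$ has a smooth Lagrangian $F$.
Put $h(x,\theta)=F(x,(\cos\theta,\sin\theta))$. The function
$w=h+h_{\theta\theta}\ge0$ is the Hessian $F_{vv}$, so it is a function of
the oriented line. At each $x$ it is orthogonal to $\cos\theta$ and
$\sin\theta$. If $p$ is the signed distance of a line from the origin, then
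$|dp|=|\sin(\phi-\theta)|\,ds$ along a segment. So this orthogonality says
precisely that $\nu=w\,d\phi\,dp$ is balanced. Likewise, the Lagrangian of
$\rho_\nu$ is the convolution $G*w$ in the angle, where
$$
 G(\alpha)=\frac{\sigma(\alpha)\sin\alpha}{2\pi},\qquad
 G''+G=\delta-\frac{\cos\alpha}{\pi}.
$$
Therefore $(\partial_\theta^2+1)(h-G*w)=0$, and the two Lagrangians differ
by a $1$-form. Both satisfy \eqref{hamel}, so this form is exact.

In general, take the approximations $\rho_i$ of Theorem~\ref{limit} and
their measures $\nu_i$. By~\eqref{angle}, the lines meeting $[a,b]$ have
$\nu_i$-mass $2\rho_i(a,b)+2\rho_i(b,a)$. Applied to the sides of large
polygons, this bounds the $\nu_i$ on compact sets, so a subsequence
converges vaguely to some $\nu$. Applied to small triangles around a point,
it shows that pencils are $\nu$-null. The function $\epsilon$ and the
integrand of \eqref{angle} are bounded, compactly supported, and continuous
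off two pencils. Hence $\nu$ is balanced and $\rho_{\nu_i}\to\rho_\nu$
pointwise. So $\rho-\rho_\nu$ is a continuous pointwise limit of functions
$f_i(b)-f_i(a)$, and it has the same form.

For uniqueness, average $\rho_\nu(a,b)+f(b)-f(a)$ over motions near the
identity. This replaces $f$ by a smooth function and $\nu$ by a balanced
measure with a smooth density. The density is recovered as
$h+h_{\theta\theta}$. Thus $\rho$ determines all these averages of $\nu$,
and hence $\nu$ itself.
\end{proof}

Taking thin triangles, we see that the triangle inequality is strict for
all noncollinear triples exactly when $\nu$ has full support. If $\nu$ is
invariant under reversal of lines, the angles in~\eqref{angle} cancel and
Busemann's formula remains.

\medskip
{\bf 3. Rigidity of the non-symmetric part.}
The function $g_+$ can be changed locally. The function $g_-$ cannot, and
this has consequences even for continuous metrics. Call $\rho$
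\emph{essentially symmetric} if $\rho(a,b)-\rho(b,a)=f(b)-f(a)$ for some
$f$. Equivalently, every triangle has the same perimeter in both
directions.

\begin{theorem}\label{rigid}
Let $\rho$ be a projective distance on $\Omega\subset\R^n$, with Lagrangian
$F$ given by \eqref{weak}.

{\rm(a)} If $Y$ is a spherical harmonic of degree $2s+1\ge3$, then
$m_Y(x)=\int_{S^{n-1}}F(x,v)Y(v)\,dv$ satisfies $\Delta^sm_Y=0$. In
particular, $m_Y$ is real analytic.

{\rm(b)} If $\rho$ is essentially symmetric on some ball, then it is
essentially symmetric on $\Omega$.

{\rm(c)} If $\Omega=\R^n$ and $\rho(a,b)$ is bounded for $|a-b|\le1$, then
there are a sublinear function $M$ and a continuous function $f$ such that
$$
 \rho(a,b)-\rho(b,a)=M(b-a)-M(a-b)+f(b)-f(a).
$$
\end{theorem}

\begin{proof}
(a) By Theorem~\ref{limit} and linearity, it suffices to treat
\eqref{formula} with $g_-=p^mY'$ as in~\eqref{gen}. Then
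$m_Y=\lambda_{2s+1}\int(\xi\cdot x)^mYY'\,d\xi$. So $\Delta^sm_Y$ is zero
for $m<2s$, and is otherwise a multiple of
$\int(\xi\cdot x)^{m-2s}YY'\,d\xi$. This integral vanishes, because
$(\xi\cdot x)^{m-2s}Y$ has degree $m+1<\deg Y'$.

(b) If $\rho$ is essentially symmetric, then $F(x,v)-F(x,-v)$ is linear in
$v$, so all the $m_Y$ vanish. Conversely, suppose they all vanish. The same
then holds for the smooth averages of $\rho$. These have $g_-=0$
by~\eqref{nonzero}, so they are essentially symmetric, and so is their
limit $\rho$. The assertion now follows from analyticity.

(c) By \eqref{weak}, the convolution of $m_Y$ with a test function is
bounded. It is polyharmonic, hence constant. So each $m_Y$ is constant. Put
$M(v)=\int F(x,v)\varphi(x)\,dx$, where $\varphi\ge0$ is a test function
with integral $1$. This function is sublinear, by the triangle inequality.
For the projective distance $\rho(a,b)+M(a-b)$ all the $m_Y$ vanish, so it
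is essentially symmetric.
\end{proof}

For periodic $C^2$ Finsler metrics, the conclusion of (c) follows from the
theorem of \'Alvarez Paiva and Barbosa Gomes~\cite{AB}.

\medskip
{\bf 4. Application to areas in projective space.}
Busemann~\cite{B2} posed the analog of Hilbert's problem for
$r$-dimensional areas. Its smooth form, studied by Gelfand and
Smirnov~\cite{GS}, asks for all projective \emph{$r$-densities}, that is,
projective Lagrangians independent of orientation. Write $\Gr_k$ for the
Grassmannian of $k$-dimensional subspaces of $\R^{n+1}$. A real function
$\mu\in C^\infty(\Gr_r)$ defines a smooth \emph{Crofton density} on $\RP^n$
by
$$
 \int_\Sigma L=\int_{\Gr_r}
 \#\big(\Sigma\cap\mathbb P(Z^\perp)\big)\,\mu(Z)\,dZ .
$$
Crofton densities are projective, and the converse is known for $r=1$ and
$r=n-1$ (see \cite{GS,AF}). For intermediate $r$ the converse fails in
affine space, where the cosine transform is not onto (see \cite{AF,ABe}). I
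know of no earlier classification on $\RP^n$ in this range.

Let $1\le r\le n-1$. For $P\in\Gr_{r+1}$ let $S_P$ be the unit sphere of
$P$. Dividing by the standard area, we identify an $r$-density on $\RP^n$
with a smooth family of even functions $L_P$ on the spheres $S_P$. For
$\Phi\in C^\infty(\Gr_r)$, let $\Phi_{P,j}$ be the harmonic component of
degree $j$ of the function $\alpha\mapsto\Phi(P\cap\alpha^\perp)$ on $S_P$.

\begin{theorem}\label{area}
The smooth projective $r$-densities on $\RP^n$ are exactly
\begin{equation}\label{dens}
 L_P=c+\sum_{j=2,4,\dots}\frac{\Phi_{P,j}}{c_j},\qquad
 c_j=\frac{(-1)^{j/2+1}\,\pi^{(r+1)/2}\,\Gamma(j/2)}
 {\Gamma\big((j+r+1)/2\big)},
\end{equation}
with arbitrary $c\in\R$ and $\Phi\in C^\infty(\Gr_r)$. The density
determines $c$, and it determines $\Phi$ up to an additive constant.
\end{theorem}

\begin{proof}
The $c_j$ are the Funk--Hecke eigenvalues of the kernel
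$\log|\alpha\cdot x|$ on $S^r$. (They are obtained by differentiating the
rank one case of \eqref{eigen} below at $\lambda=0$.) Their inverses grow
polynomially, so \eqref{dens} defines a smooth density.

For any $r$-density $L$, define a smooth function of the flag $Q\subset P$,
where $Q=P\cap\alpha^\perp$ and $\alpha\in S_P$, by
$$
 \Psi(Q,P)=\int_{S_P}\log|\alpha\cdot x|\;L_P(x)\,dx .
$$
This is the action with the weight $\chi=\log|\alpha\cdot x|$. Take a unit
vector $w\in P^\perp$, and rotate $S_P$ through the angle $s$ in the plane
of $\alpha$ and $w$. Then $Q$ stays fixed, and $P_s$ runs over a pencil
with initial velocity $\alpha\otimes w\in P\otimes P^\perp=T_P\Gr_{r+1}$.
The variation of the point $x$ is $(\alpha\cdot x)w$.

In~\cite{V} the last term of \eqref{stokes} is removed by taking variations
supported away from $d\chi$. Here the zero of the variation cancels the
pole of $d\chi$ instead. Write $\dv L=(\alpha\cdot x)E(x,w)\,dx$, and write
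the last integrand of \eqref{stokes} as
$(\alpha\cdot x)\,\nabla\chi\cdot\Pi(x,w)\,dx$. The function $E$ and the
tangent vector field $\Pi$ are smooth, linear in $w$ and independent of
$\alpha$. The density is projective if and only if $E=0$ for all $P$ and
$w$. Apply \eqref{stokes} with
$\chi=\frac12\log((\alpha\cdot x)^2+\eps)$ and let $\eps\to0$. Dominated
convergence gives
\begin{equation}\label{key}
 \frac d{ds}\Big|_{s=0}\Psi(Q,P_s)=
 \int_{S_P}(\alpha\cdot x)\log|\alpha\cdot x|\;E(x,w)\,dx
 -B(\alpha\otimes w),
\end{equation}
where $B(\alpha\otimes w)=\int\alpha\cdot\Pi(x,w)\,dx$. The last expression
is bilinear, so $B$ is an ordinary smooth $1$-form on $\Gr_{r+1}$. With
$\chi=1$ we get
\begin{equation}\label{total}
 \frac d{ds}\Big|_{s=0}\int_{S_{P_s}}L_{P_s}\,dx
 =\int_{S_P}(\alpha\cdot x)\,E(x,w)\,dx .
\end{equation}

Suppose $L$ is projective. By \eqref{total}, the mean $c$ of $L_P$ does not
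depend on $P$. By \eqref{key}, $B$ has zero integral over every pencil. We
claim that $B$ is closed.

The subspaces $P$ lying between two fixed nested subspaces, of dimensions
$r$ and $r+3$ or of dimensions $r-1$ and $r+2$, form a projective plane
whose lines are pencils. Lift $B$ to the sphere covering such a plane. Then
$dB$ is an odd function times the area form, and its integral over every
hemisphere is zero. An odd function with this property vanishes, by Funk's
theorem~\cite{F}. Hence
$$
 dB(\alpha\otimes w,\alpha\otimes w')=0,\qquad
 dB(\alpha\otimes w,\alpha'\otimes w)=0 .
$$
So $dB(\alpha\otimes w,\alpha'\otimes w')$ is skew in $\alpha,\alpha'$ and
skew in $w,w'$. It is therefore symmetric in its two arguments, and
$dB=0$.

The fundamental group of $\Gr_{r+1}$ is finite, so $B=d\Theta$. By
\eqref{key}, the function $\Psi(Q,P)+\Theta(P)$ does not depend on
$P\supset Q$. Call it $\Phi(Q)$. Comparing harmonics on $S_P$
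gives~\eqref{dens}.

Conversely, let $L$ be given by \eqref{dens}. Then
$\Psi(Q,P)=\Phi(Q)-\Theta(P)$ for a smooth function $\Theta$. So the
integral in \eqref{key} equals $(B-d\Theta)(\alpha\otimes w)$, which is
linear in $\alpha$. The function $E(\cdot,w)$ is odd, because $L$ is
invariant under the antipodal map. By \eqref{nonzero} in dimension $r+1$,
it is a harmonic of degree one. The left side of \eqref{total} vanishes, so
$E=0$.

Finally, if $L=0$, then $c=0$ and $\Phi$ is constant on each set
$\{Q: Q\subset P\}$. Any two points of $\Gr_r$ are joined by a chain of
such sets, so $\Phi$ is constant.
\end{proof}

To decide which of these densities are Crofton, we use the known spectrum
of the cosine transforms~\cite{OP}. Put $q=\min(r,n+1-r)$. The space
$L^2(\Gr_r)$ is the sum of irreducible $O(n+1)$-modules $V_m$ of highest
weights $2m$, where $m=(m_1\ge\dots\ge m_q\ge0)$. We set $m_i=0$ for $i>q$.
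Let $|\cos(Q,Z)|$ be the absolute value of the scalar product of the unit
$r$-vectors of $Q$ and $Z$. For $\lambda\ge0$, the operator with kernel
$|\cos(Q,Z)|^\lambda$ acts on $V_m$ by
\begin{equation}\label{eigen}
 \eta_m(\lambda)=(-1)^{|m|}\,\eta_0(\lambda)\prod_{i=1}^q
 \frac{\big((1-i-\lambda)/2\big)_{m_i}}
 {\big((n+2-i+\lambda)/2\big)_{m_i}} .
\end{equation}
Here $(a)_k=a(a+1)\cdots(a+k-1)$, and $\eta_0(\lambda)>0$ is the eigenvalue
on constants.

\begin{theorem}\label{crofton}
The density \eqref{dens} is a Crofton density if and only if $\Phi$ has no
component in any $V_m$ with $m_3\ge2$. Consequently, all smooth projective
$r$-densities on $\RP^n$ are Crofton densities if and only if $r\le2$ or
$r=n-1$.
\end{theorem}

\begin{proof}
Let $L$ be the Crofton density of $\mu$. For almost every $Z$, the space
$P\cap Z^\perp$ is a line. Let $x_Z$ be a unit vector on it. Then
$$
 \int_{S_P}L_P\,dx=2\int\mu\,dZ,\qquad
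 \Psi(Q,P)=2\int\log|\alpha\cdot x_Z|\,\mu(Z)\,dZ .
$$
The orthogonal projection of the unit $r$-vector of $Z$ to $\Lambda^rP$ is
$a(P,Z)$ times the Hodge dual of $x_Z$ in $P$, for some number $a(P,Z)$. So
$|\cos(Q,Z)|=|a(P,Z)|\,|\alpha\cdot x_Z|$. It follows that $L$ has the form
\eqref{dens} with
$$
 \Phi(Q)=2\int\log|\cos(Q,Z)|\,\mu(Z)\,dZ .
$$
Adding a constant to $\mu$ adjusts $c$ arbitrarily and changes $\Phi$ by a
constant. So it remains to find the range of $\mu\mapsto\Phi$ modulo
constants.

This operator acts on $V_m$ by $2\eta_m'(0)$. Let $m\ne0$. At $\lambda=0$
the factor of \eqref{eigen} with $i=1$ has a simple zero, and the factors
with even $i$ do not vanish. The factor with $i=2k+1$ vanishes exactly when
$m_i>k$. Hence $\eta_m'(0)=0$ if and only if $m_3\ge2$.

For $m_3\le1$, the factors with $i\ge3$ take finitely many nonzero values
at $\lambda=0$. Stirling's formula for the first two factors then bounds
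$1/|\eta'_m(0)|$ by a polynomial in $m_1$. So the inverse operator on the
sum of these $V_m$ preserves smoothness, which proves the first assertion.
Weights with $m_3\ge2$ exist exactly when $q\ge3$, that is, when
$3\le r\le n-2$.
\end{proof}

Thus for $3\le r\le n-2$ there are positive projective areas on $\RP^n$,
arbitrarily close to the standard one, that are not Crofton densities: take
$c=1$ and a small nonzero $\Phi\in V_{(2,2,2,0,\dots,0)}$.

I end with the limits of these results. For $n\ge3$ the continuous metrics
are described as limits of smooth ones, as in the symmetric theory.
Theorems~\ref{area} and~\ref{crofton} concern symmetric areas on the whole
of $\RP^n$, and they characterize when planes are extremal. They do not
decide when planes are absolute minimizers, and they do not cover
non-symmetric areas or areas on convex domains for $r\ge2$.

\begin{thebibliography}{99}

\bibitem{ABe} S.~Alesker, J.~Bernstein, Range characterization of the
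cosine transform on higher Grassmannians, Adv. Math. 184 (2004), 367--379.

\bibitem{Al} R.~Alexander, Planes for which the lines are the shortest
paths between points, Illinois J. Math. 22 (1978), 177--190.

\bibitem{A1} J.~C.~\'Alvarez Paiva, Asymmetry in Hilbert's fourth problem,
arXiv preprint, 2013.

\bibitem{A2} J.~C.~\'Alvarez Paiva, Rigidity results for geodesically
reversible Finsler metrics, arXiv preprint, 2021.

\bibitem{AB} J.~C.~\'Alvarez Paiva, J.~Barbosa Gomes, Periodic solutions of
Hilbert's fourth problem, arXiv preprint, 2018.

\bibitem{AF} J.~C.~\'Alvarez Paiva, E.~Fernandes, Gelfand transforms and
Crofton formulas, Selecta Math. 13 (2007), 369--390.

\bibitem{Am} R.~V.~Ambartzumian, A note on pseudo-metrics on the plane,
Z. Wahrsch. Verw. Gebiete 37 (1976), 145--155.

\bibitem{B2} H.~Busemann, Geometries in which the planes minimize area,
Ann. Mat. Pura Appl. 55 (1961), 171--189.

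\bibitem{B} H.~Busemann, Problem IV: Desarguesian spaces, Proc. Sympos.
Pure Math. 28 (1976), 131--141.

\bibitem{F} P.~Funk, \"Uber eine geometrische Anwendung der Abelschen
Integralgleichung, Math. Ann. 77 (1916), 129--135.

\bibitem{GS} I.~M.~Gelfand, M.~M.~Smirnov, Lagrangians satisfying Crofton
formulas, Radon transforms, and nonlocal differentials, Adv. Math. 109
(1994), 188--227.

\bibitem{H} G.~Hamel, \"Uber die Geometrieen, in denen die Geraden die
K\"urzesten sind, Math. Ann. 57 (1903), 231--264.

\bibitem{He} S.~Helgason, The Radon Transform, 2nd ed., Birkh\"auser, 1999.

\bibitem{Ho} L.~H\"ormander, The Analysis of Linear Partial Differential
Operators I, Springer, 1983.

\bibitem{J} F.~John, The ultrahyperbolic differential equation with four
independent variables, Duke Math. J. 4 (1938), 300--322.

\bibitem{OP} G.~\'Olafsson, A.~Pasquale, The $\mathrm{Cos}^\lambda$ and
$\mathrm{Sin}^\lambda$ transforms as intertwining operators between
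generalized principal series representations of $SL(n+1,\mathbb K)$,
Adv. Math. 229 (2012), 267--293.

\bibitem{Pa} A.~Papadopoulos, Hilbert's fourth problem, in: Handbook of
Hilbert Geometry, European Mathematical Society, 2014.

\bibitem{P} A.~V.~Pogorelov, Hilbert's Fourth Problem, Winston and Wiley,
1979.

\bibitem{Sz} Z.~I.~Szab\'o, Hilbert's fourth problem. I, Adv. Math. 59
(1986), 185--301.

\bibitem{V} Th.~Voronov, Complex generated by variational derivatives.
Lagrangian formalism of infinite order and a generalized Stokes' formula,
arXiv preprint, November 1997.

\end{thebibliography}
\end{document}
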